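\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[text={425pt,650pt},centering]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\al}{\alpha}
\newcommand{\gam}{\gamma}
\newcommand{\del}{\delta}
\newcommand{\ep}{\varepsilon}
\newcommand{\lam}{\lambda}
\newcommand{\sig}{\sigma}
\newcommand{\ol}{\overline}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

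\title[Ma\~n\'e's conjecture beyond $C^2$]
{Ma\~n\'e's conjecture beyond the $C^2$ topology and generic uniqueness sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Ma\~n\'e's conjecture in the $C^{2,\sig}$ topology, for $0\le\sig<1/20$, on closed manifolds of every dimension: a smooth potential with arbitrarily small $C^{2,\sig}$ norm reduces the Mather set of a smooth Tonelli Hamiltonian to one hyperbolic periodic orbit or equilibrium. As an application, we describe the uniqueness set of the additive eigenvalue problem, and the large time profiles, for an open dense set of potentials.
\end{abstract}

\maketitle

\section{Introduction}
Let $M$ be a smooth closed connected manifold of dimension $n$. Let $H\in C^\infty(T^*M)$ satisfy
\begin{itemize}
\item[(H1)] $D^2_{pp}H(x,p)$ is positive definite at every $(x,p)$,
\item[(H2)] $H(x,p)/|p|\to+\infty$ as $|p|\to\infty$, uniformly in $x$.
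\end{itemize}
Given a potential $V\in C^2(M)$, consider the additive eigenvalue problem
\[
{\rm (E)}\qquad H(x,Dw)=V(x)+\al\qquad\text{in } M.
\]
It has viscosity solutions for exactly one constant $\al=\al(V)$. There may be many solutions, but two of them which agree on the projected Mather set agree everywhere \cite{Fa,FS}. Mitake and Tran \cite{MT} gave a PDE proof of this fact and extended it to degenerate viscous equations.

This leaves the question of what the uniqueness set looks like. It can be a Cantor set or all of $M$. Ma\~n\'e \cite{Ma1,Ma2} conjectured that for a generic potential it is only a point or a closed orbit. We prove this in all dimensions, and in a topology strictly stronger than $C^2$.

\subsection{Settings and main results}
Let $L$ be the Legendre transform of $H$. A \emph{$V$-orbit} is a solution $x:\R\to M$ of the Euler--Lagrange equation of $L+V$. One has
\begin{equation}\label{mather}
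-\al(V)=\min_\mu\int_{TM}(L+V)\,d\mu,
\end{equation}
where $\mu$ ranges over the holonomic probability measures. The minimizers are the \emph{Mather measures}, and the closure of the union of their supports is the \emph{Mather set}.

Let $S_V(x,y)$ be the infimum of the $(L+V+\al(V))$-action over all curves from $y$ to $x$. A curve $x:\R\to M$ is \emph{semi-static} if its action on every interval $[t_1,t_2]$ equals $S_V(x(t_2),x(t_1))$, and \emph{static} if it equals $-S_V(x(t_1),x(t_2))$. The lifts to $TM$ of static and of semi-static curves form the \emph{Aubry set} and the \emph{Ma\~n\'e set}, respectively. The Mather set lies in the Aubry set, which lies in the Ma\~n\'e set.

\begin{defn}
Let $\cO$ be the set of $V\in C^2(M)$ whose Ma\~n\'e set is a single hyperbolic equilibrium, or a single periodic orbit which is hyperbolic in its energy level.
\end{defn}

For $V\in\cO$ the three sets coincide. Our main result is the following.

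\begin{thm}\label{thm:main}
Assume {\rm(H1)--(H2)}, and let $0\le\sig<1/20$. For every $\ep>0$ there is $V\in\cO\cap C^\infty(M)$ with $\|V\|_{C^{2,\sig}}<\ep$.
\end{thm}

Let $X^\sig$ be the closure of $C^\infty(M)$ in $C^{2,\sig}(M)$. In particular, $X^0=C^2(M)$.

\begin{cor}\label{cor:main}
Assume {\rm(H1)--(H2)}, and let $0\le\sig<1/20$. Then $\cO\cap X^\sig$ is open and dense in $X^\sig$.
\end{cor}

Ma\~n\'e \cite{Ma1} proved that the Mather measure is generically unique. Figalli and Rifford \cite{FR} proved the density statement in the $C^1$ topology, and in the $C^2$ topology under additional regularity assumptions on a critical subsolution. On surfaces, Contreras, Figalli and Rifford \cite{CFR} proved $C^2$-generic hyperbolicity of the Aubry set, and Contreras \cite{C2} deduced the $C^2$ conjecture. Theorem \ref{thm:main} goes beyond these results in both dimension and topology. The exponent $1/20$ is not optimized. We do not settle the conjecture in the $C^3$ or $C^\infty$ topology.

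The $C^2$ topology is critical for the following reason. Closing an orbit which returns to distance $r$ costs an action of order $r^2$. A potential of width $r$ which is bounded in $C^2$ can have height $r^2$, but one which is bounded in $C^{2,\sig}$ has height at most $Cr^{2+\sig}$. The proof has to recover this loss of a power.

We do so by a dichotomy. In Section \ref{sec:attract} we minimize, over loops of bounded period, the action plus a logarithmic self-attraction. This produces a small potential which is transversally convex along the minimizing loop. If the action of the loop is very small, a further perturbation makes nearby static curves approach each other exponentially. This case is finished in Section \ref{sec:contracting} by a counting argument at a point where $\al$ has a quadratic upper bound. Otherwise, all loops of small action are long. We show in Section \ref{sec:channel} that a weak channel around the shortest one then creates extremely close returns, and that such returns suffice.

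Some of the tools come from earlier work. Channels around a loop whose action is small compared with its self-approach, and the cutting of loops, are used in \cite{YH,C1,HLMXZ,C2}. The use of a squared distance to create hyperbolicity is from \cite{CI}. Lemma \ref{lem:graph} is a quantitative form of estimates of Mather \cite{Mat} and Fathi \cite{Fa}. The choice of the potential in Section \ref{sec:contracting} is the standard device of smooth variational principles. For the related problem of ergodic optimization of smooth functions over expanding circle maps, see \cite{GSZ}.

\subsection{Application}
Let $M=\T^n$ and consider the Cauchy problem
\[
{\rm (C)}\qquad u_t+H(x,Du)=V(x)\ \text{ in }\T^n\times(0,\infty),\qquad u(\cdot,0)=u_0\in{\rm Lip}(\T^n).
\]

\begin{thm}\label{thm:app}
Assume {\rm(H1)--(H2)}, and let $0\le\sig<1/20$. For all $V$ in an open dense subset of $X^\sig$, the projected Mather set $\cM$ is a point or a simple closed curve, and for any one point $y\in\cM$:
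\begin{itemize}
\item[(i)] the solutions of {\rm(E)} are the functions $S_V(\cdot,y)+{\rm const}$,
\item[(ii)] $u(x,t)+\al(V)t\to S_V(x,y)+\min_z\{u_0(z)+S_V(y,z)\}$ uniformly as $t\to\infty$.
\end{itemize}
\end{thm}

For a residual set of potentials, (i) and (ii) already follow from \cite{Ma1,DS}. The new points are the openness and the shape of $\cM$.

\section{Preliminaries}\label{sec:prelim}
Let $\cC$ be the set of smooth potentials whose Aubry set contains a periodic orbit or an equilibrium. We use the following result of Contreras and Iturriaga \cite[Theorem D and p.~934]{CI}; see also \cite[Section 1]{C2}.

\begin{thm}\label{thm:CI}
The set $\cO$ is open in $C^2(M)$, and every element of $\cC$ is a $C^\infty$ limit of smooth elements of $\cO$.
\end{thm}

So it is enough to approximate $0$ by elements of $\cC$. \emph{Until the end of Section \ref{sec:contracting} we assume that $0\notin\cC$.} The letters $c,C$ denote positive constants depending only on $M$, $L$ and $\sig$, unless stated otherwise.

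Embed $M$ in $\R^N$, and fix a closed tubular neighborhood $\cN$ with nearest point projection $\pi$. Distances are Euclidean. Potentials are functions on $\cN$, with norms taken there, although only their restrictions to $M$ affect the dynamics. A function on $M$ is extended by composition with $\pi$, and $L$ is extended as $L(\pi(x),D\pi(x)v)$. The $(L+W\circ\pi)$-action of a curve in $\cN$ is the action of its projection. Hence $W$-orbits are critical for this action under all variations in $\R^N$.

We recall some facts from \cite{Fa}. The function $\al$ is nonincreasing and $1$-Lipschitz for the uniform norm. For each $W$, fix a solution $u_W$ of (E) with potential $W$. These solutions are uniformly Lipschitz when $\|W\|_\infty$ is bounded. The \emph{excess}
\[
e_W(x;t_1,t_2)=\int_{t_1}^{t_2}\big(L(x,\dot x)+W(x)+\al(W)\big)\,dt-u_W(x(t_2))+u_W(x(t_1))
\]
is nonnegative on all absolutely continuous curves, and vanishes on static curves. The Aubry set is nonempty, compact and invariant under the Euler--Lagrange flow, and Mather measures are invariant. We write $\cA(W)\subset M$ for the projected Aubry set.

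A \emph{loop} of period $T$ is an absolutely continuous map $\gam:\R/T\Z\to M$. Its \emph{action} is $a_W(\gam)=e_W(\gam;0,T)$. By Tonelli's theorem, $a_W$ has a minimizer among the loops of period $T$. It is a $W$-orbit, and the minimum is continuous in $T$. Closing a static arc $x|_{[t_1,t_2]}$ by a unit speed geodesic gives a loop with
\begin{equation}\label{close}
a_W(\gam)\le C|x(t_2)-x(t_1)|,\qquad 0\le T-(t_2-t_1)\le C|x(t_2)-x(t_1)|.
\end{equation}
In particular, there are loops of period $T\ge1$ with arbitrarily small action. Since $0\notin\cC$, no loop has $a_0(\gam)=0$. So there is $\eta_0\in(0,1]$ such that
\begin{equation}\label{short}
a_W(\gam)\ge4\eta_0\qquad\text{if }\|W\|_\infty\le\eta_0\text{ and }1\le T\le2.
\end{equation}
Put $\cP=\{W:\|W\|_{C^2}\le\eta_0\}$.

\begin{lem}\label{lem:speed}
There is $\ep_0>0$ with the following property. If $\|W\|_\infty\le\eta_0$ and a $W$-orbit $x$ satisfies $e_W(x;t,t+1)\le\ep_0$ for some $t$, then $c\le|\dot x|\le C$ on $\R$. If this excess is zero, then $x$ has energy $\al(W)$.
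\end{lem}

\begin{proof}
By superlinearity the speed is bounded at some time in $[t,t+1]$. The energy $E=D_vL\cdot\dot x-L-W$ is constant, so the speed is bounded at all times. Running through $x|_{[t,t+1]}$ in time $1+h$ changes the excess by $h(\al(W)-E)+O(h^2)$. Since the excess stays nonnegative, $|E-\al(W)|\le Ce_W(x;t,t+1)^{1/2}$. By \eqref{short} for constant loops, $L(x,0)+W+\al(W)\ge4\eta_0$. For small $\ep_0$ we obtain $D_vL\cdot\dot x-L(x,\dot x)+L(x,0)\ge\eta_0$, which bounds $|\dot x|$ from below.
\end{proof}

We call such orbits \emph{regular}. They include the static curves, and the closed orbits with $T\ge1$ and $a_W(\gam)\le\ep_0T$. They satisfy $|\ddot x|\le C$ if $\|DW\|_\infty\le1$, and are bounded in $C^3$ if $W\in\cP$.

For a regular orbit with $|\ddot x|\le C$, the function $s\mapsto|z-x(s)|^2$ is uniformly convex wherever it is small. Hence there are $\tau_0\in(0,1/4)$ and $r_0>0$ such that the following holds for every $z\in\R^N$.
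\begin{itemize}
\item[(P)] Call $s_i$ a \emph{passage} if it is a local minimum point of $|z-x(\cdot)|^2$ and $d_i:=|z-x(s_i)|<r_0$. Passages are nondegenerate and more than $2\tau_0$ apart. Every $s$ with $|z-x(s)|<r_0$ is within $\tau_0$ of a passage. If $|s-s_i|\le\tau_0$, then $|z-x(s)|\ge d_i$, and the segment from $x(s)$ to $x(s_i)+(s-s_i)\dot x(s_i)$ is at distance at least $c(d_i+|s-s_i|)$ from $z$.
\end{itemize}
Iterating short loops in \eqref{short}, we also see that for $W\in\cP$,
\begin{equation}\label{short2}
a_W(\gam)\ge c\qquad\text{if }\tau_0\le T\le2.
\end{equation}

\begin{lem}\label{lem:graph}
Let $W'\in\cP$, and let $x$ be a regular $W'$-orbit. Suppose that either $W=W'$, or $W\in\cP$ and $W\le W'$. If
\[
e_W(x;-1,1)+\int_{-1}^1(W'-W)(x)\,dt\le b,
\]
then, with $p=D_vL(x(0),\dot x(0))$,
\begin{equation}\label{expansion}
|u_W(z)-u_W(x(0))-p\cdot(z-x(0))|\le b+C|z-x(0)|^2\qquad\text{for all }z\in M.
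\end{equation}
If $y$ is another such orbit, with the same $W$ and $b$ but possibly another $W'$, then
\begin{equation}\label{graph}
|\dot x(0)-\dot y(0)|\le C\big(|x(0)-y(0)|+\sqrt b\big).
\end{equation}
\end{lem}

\begin{proof}
We may assume that $\zeta=z-x(0)$ is small. Since $W\le W'$, the increment of $u_W$ along any curve is at most its $(L+W'+\al(W))$-action. Apply this to $\pi(x(t)+(1+t)\zeta)$ on $[-1,0]$ and to $\pi(x(t)+(1-t)\zeta)$ on $[0,1]$. By the first variation formula, their actions differ from those of $x$ by $\pm p\cdot\zeta+O(|\zeta|^2)$. This gives the two inequalities in \eqref{expansion}.

Let $q$ be the momentum of $y$ at time $0$, and let $h>|x(0)-y(0)|+\sqrt b$. Comparing the two expansions gives $|(p-q)\cdot(z-x(0))|\le Ch^2$ for all $z\in M$ with $|z-x(0)|\le h$. As $p$ and $q$ are tangent to $M$ at $x(0)$ and $y(0)$, we get $|p-q|\le Ch$. Now apply the inverse Legendre transform.
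\end{proof}

With $b=0$, \eqref{graph} is the Lipschitz graph property of static curves. The \emph{gap} of a loop of period $T\ge1$ is
\[
g(\gam)=\min\{|\gam(s)-\gam(s')|:\dist_{\R/T\Z}(s,s')\ge\tau_0\}.
\]

\begin{lem}\label{lem:cut}
There is $C_*\ge1$ with the following property. Let $W\in\cP$, and let $\gam$ be a closed $W$-orbit of period $T\ge1$ with $a_W(\gam)+g(\gam)\le c$. Then there are loops $\gam_1,\gam_2$ with periods $T_1,T_2>2$ such that $T_1+T_2=T$ and
\[
a_W(\gam_1)+a_W(\gam_2)\le a_W(\gam)+C_*g(\gam)^2.
\]
\end{lem}

\begin{proof}
Let $s,s'$ realize the gap. Add to $\gam$ a tent function supported in $[s'-\tau_0,s'+\tau_0]$, with value $\gam(s)-\gam(s')$ at $s'$, and project by $\pi$. Since $\gam$ is critical, the action grows by at most $C_*g(\gam)^2$. The new loop takes the same value at $s$ and $s'$, so it splits into two loops. Their periods exceed $2$ by \eqref{short2}.
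\end{proof}

We fix $A=400C_*$.

\section{Confinement and contraction}\label{sec:tools}
The first lemma keeps static curves near a given loop.

\begin{lem}\label{lem:confine}
Let $W,W+V\in\cP$ with $V\ge0$. Let $\gam$ be a closed $W$-orbit of period $T\ge1$ with
\[
a_W(\gam)+\int_0^TV(\gam)\,ds\le m\le\ep_0 .
\]
Put $d=\dist(\cdot,\gam)$. For a static curve $x$ of $W+V$, define the cost
\[
J(x;t_1,t_2)=e_W(x;t_1,t_2)+\int_{t_1}^{t_2}V(x)\,dt .
\]
\begin{itemize}
\item[(i)] Some static curve satisfies $J(x;0,t)\le mt/T$ for all $t\ge0$.
\item[(ii)] There is $c_0\in(0,1)$ with the following property. Suppose that $m\le A\rho^2$, $0<\kappa\le\rho^2$, and $V\ge\kappa$ on $\{d\ge\rho/2\}$. If $J(x;t-2,t+2)\le c_0\kappa$, then $d(x(t))<\rho$, and $|\dot x(t)-\dot\gam(s)|\le C\rho$ whenever $|x(t)-\gam(s)|\le\rho$.
\item[(iii)] If $m\le\rho_1^2$ and $V>3m$ on $\{d\ge\rho_1\}$, then $J(x;t-2,t+2)\le C\rho_1^2$ for all static curves $x$ and all $t$.
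\end{itemize}
\end{lem}

\begin{proof}
Put $\vartheta=\al(W)-\al(W+V)$ and $f=u_{W+V}-u_W$. Since $V\ge0$ and $a_{W+V}(\gam)\ge0$, we have $0\le\vartheta\le m/T$. Along static curves of $W+V$,
\begin{equation}\label{cost}
J(x;t_1,t_2)=f(x(t_2))-f(x(t_1))+\vartheta(t_2-t_1).
\end{equation}
For (i), start $x$ at a maximum point of $f$ on $\cA(W+V)$.

For (ii), apply \eqref{graph} to $x$ and $\gam$. It gives
\[
|\dot x(t')-\dot\gam(s)|\le C(|x(t')-\gam(s)|+\rho)\qquad\text{for }|t'-t|\le1\text{ and all }s.
\]
Hence $|\frac{d}{dt'}d(x(t'))|\le C(d(x(t'))+\rho)$ almost everywhere on this interval. If $d(x(t))\ge\rho$, then $d(x)\ge\rho/2$ during a time at least $c$, and so $J(x;t-2,t+2)\ge c\kappa$. Take $c_0<c$.

For (iii), let $x$ be the curve in (i). Then $J(x;0,3)\le3m$, so there are $t\in[1,2]$ and a point $z$ of $\gam$ with $|x(t)-z|<\rho_1$. Apply \eqref{expansion} at $x(t)$ to both $u_W$ and $u_{W+V}$. The linear terms are the same, so $|f(z)-f(x(t))|\le C\rho_1^2$. By \eqref{cost}, $f(x(t))\ge f(x(0))-2m$. Thus
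\[
\max_{\cA(W+V)}f\le\max_\gam f+C\rho_1^2 .
\]
Going backward from a minimum point gives the corresponding bound for the minima. For $s_1\le s_2\le s_1+T$, the inequality $e_{W+V}(\gam;s_1,s_2)\ge0$ yields $f(\gam(s_2))-f(\gam(s_1))\le m$. So the oscillation of $f$ on $\cA(W+V)$ is at most $C\rho_1^2$, and \eqref{cost} gives (iii).
\end{proof}

Let $x,y$ be static curves of the same potential in $\cP$, and let $\rho$ be small. We say that $y$ \emph{follows $x$ within $\rho$} on an interval $I$ if $|y(\phi(t))-x(t)|\le\rho$ on $I$ for a continuous function $\phi$. By the graph property and the implicit function theorem, we can change $\phi$ by $O(\rho)$ so that
\[
\xi(t):=y(\phi(t))-x(t)\quad\text{satisfies}\quad \xi\cdot\dot x=0,\quad|\xi|\le2\rho .
\]
We always make this choice. Differentiating $\xi\cdot\dot x=0$ and using the graph property gives
\begin{equation}\label{lip}
|\dot\phi-1|+|\dot\xi|\le C|\xi| .
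\end{equation}

\begin{lem}\label{lem:contract}
There is $c_1>0$ with the following property. Let $W,W+V\in\cP$, $\Lambda\ge\max\{1,\|W\|_{C^4}\}$, $0<\lam\le1$ and $b>0$, and assume that
\[
\Lambda b\le c_1\lam^{5/2},\qquad\|DV\|_\infty\le c_1\lam .
\]
Let $x,y$ be static curves of $W+V$ such that $y$ follows $x$ on $I$. Suppose that $e_W(x;t,t+1)\le b$ for all $[t,t+1]\subset I$, and that
\begin{equation}\label{monotone}
|\xi|^2\le b,\qquad(DV(x+\xi)-DV(x))\cdot\xi\ge\lam|\xi|^2\qquad\text{on }I.
\end{equation}
Then $|\xi(t)|\le C\exp(-c\sqrt\lam\,\dist(t,\partial I))$ for $t\in I$.
\end{lem}

\begin{proof}
Put $Y=y\circ\phi$, $\omega=\dot\phi-1$, $\ol V=V\circ\pi$, and
\[
F(z,v,w)=w\big(L(z,v/w)+W(\pi(z))\big).
\]
A triple $(z,\dot z,w)$ with $w>0$ describes the curve $\pi(z)$ run with time element $w\,dt$, and $\int F\,dt$ is its $(L+W)$-action. Both $x$ and $y$ have energy $\al(W+V)$. Hence $Z_1=(x,\dot x,1)$ and $Z_2=(Y,\dot Y,\dot\phi)$ are critical for
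\[
\int\big[F+w(\ol V(z)+\al(W+V))\big]\,dt
\]
under compactly supported variations of $z$ and $w$.

For a Lipschitz function $\theta$, put $\Xi_\theta=(\theta\xi,\frac{d}{dt}(\theta\xi),\theta\omega)$. Then $Z_2-Z_1=\Xi_1$. Let $B=\int_0^1D^2F(Z_1+r\Xi_1)\,dr$. For $\theta$ supported in $I$, test both criticality conditions with $\Xi_{\theta^2}$ and subtract:
\[
\int B[\Xi_1,\Xi_{\theta^2}]+\theta^2\Big\{(D\ol V(Y)-D\ol V(x))\cdot\xi+\omega D\ol V(Y)\cdot\xi+\omega(V(Y)-V(x))\Big\}\,dt=0 .
\]
On $M$, $D\ol V$ is the tangential part of $DV$. The normal parts of $\xi$ at $x$ and at $Y$ are $O(|\xi|^2)$. By \eqref{lip} and \eqref{monotone}, the braces are therefore at least $(1-Cc_1)\lam|\xi|^2\ge\lam|\xi|^2/2$. Moreover,
\[
B[\Xi_1,\Xi_{\theta^2}]=B[\Xi_\theta,\Xi_\theta]-\dot\theta^2B[(0,\xi,0),(0,\xi,0)].
\]
Consequently,
\begin{equation}\label{cacc}
\frac\lam2\int\theta^2|\xi|^2\,dt+\int B[\Xi_\theta,\Xi_\theta]\,dt\le C\int\dot\theta^2|\xi|^2\,dt .
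\end{equation}

Let $\ell=C_1\lam^{-1/2}$ with $C_1\ge1$, and let $I'\subset I$ have length $3\ell$. Take $\theta=1$ on the middle third of $I'$, $\theta=0$ outside $I'$, and $\theta$ linear in between. Put $G=\int_{I'}|\xi|^2dt$, and assume $G>0$. By \eqref{lip},
\[
\sup|\Xi_\theta|^2+\int|\Xi_\theta|^2dt\le CG .
\]
For small $h$, the triples $Z_1\pm hG^{-1/2}\Xi_\theta$ describe curves with the same endpoints as $x|_{I'}$. Their $W$-excesses are nonnegative. Add them and use Taylor's formula, in which the odd terms cancel:
\[
0\le C\ell b+\frac{h^2}{G}\int D^2F(Z_1)[\Xi_\theta,\Xi_\theta]\,dt+C\Lambda h^4 .
\]
Choose $h^4=\ell b/\Lambda$. By interpolation $\|W\|_{C^3}\le C\sqrt\Lambda$, so $|B-D^2F(Z_1)|\le C\sqrt{\Lambda b}$. We conclude that
\[
\int B[\Xi_\theta,\Xi_\theta]\,dt\ge-C\sqrt{\Lambda\ell b}\,G\ge-C\sqrt{c_1C_1}\,\lam G .
\]
Take $C_1$ large and then $c_1$ small. By \eqref{cacc}, the integral of $|\xi|^2$ over the middle third of $I'$ is at most $G/6$. It is thus at most half of the larger of the integrals over the two outer thirds.

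Iterate this over adjacent blocks of length $\ell$. If $I$ contains the block centered at $t$ and $i$ further blocks on each side, the integral over the central block is at most $2^{-i}\ell b\le2^{-i}$. The conclusion follows from \eqref{lip}.
\end{proof}

\section{Channels}\label{sec:channel}
Let $\rho$ be small, and let $W$ be smooth. Let $\gam$ be a closed $W$-orbit of period $T\ge1$. Assume that
\begin{equation}\label{channel-hyp}
\|W\|_{C^2}\le\frac{\eta_0}2,\quad\|W\|_{C^4}\le\rho^{-3/2},\quad a_W(\gam)\le m\le A\rho^2,\quad\rho\le\frac{g(\gam)}{20}.
\end{equation}
Put $d=\dist(\cdot,\gam)$. By (P), each $z$ with $d(z)<10\rho$ has a unique nearest point $\gam(s(z))$. The map $s(z)\in\R/T\Z$ is smooth, and
\begin{equation}\label{dist}
D(d^2)=2(z-\gam(s(z))),\qquad Ds=\frac{\dot\gam}{|\dot\gam|^2-(z-\gam)\cdot\ddot\gam}.
\end{equation}
Fix a smooth nondecreasing function $\chi$ with $\chi(r)=r$ for $r\le25$, which is constant for $r\ge36$. The \emph{channel} is
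\[
V=\lam\rho^2\chi(d^2/\rho^2),\qquad\lam=\rho^{1/20}.
\]
By \eqref{dist}, the $C^j$ norm of $d^2$ is controlled by that of $\gam$. Hence $|D^jV|\le C\lam\rho^{2-j}$ for $j\le3$, and
\begin{equation}\label{channel-norm}
\|V\|_{C^{2,\sig}}\le C\rho^{1/20-\sig},\qquad\|V\|_{C^4}\le C\rho^{-2}.
\end{equation}
A static curve $x$ of $W+V$ is \emph{cheap} on $I$ if $J(x;t-2,t+2)\le c_0\lam\rho^2/4$ for all $t\in I$.

\begin{lem}\label{lem:channel}
If $x$ is cheap on $I$, then $d(x)<\rho$ and $1/2\le\frac d{dt}s(x(t))\le2$ on $I$. If $x$ is cheap on $[t_1-R,t_1+R]$, $y$ is cheap on $[t_2-R,t_2+R]$, and $s(x(t_1))=s(y(t_2))$, then
\[
|x(t_1)-y(t_2')|\le Ce^{-c\sqrt\lam R}\qquad\text{for some }t_2'=t_2+O(\rho).
\]
\end{lem}

\begin{proof}
Lemma \ref{lem:confine}(ii), with $\kappa=\lam\rho^2/4$, gives $d(x)<\rho$ and $\dot x=\dot\gam(s(x))+O(\rho)$. With \eqref{dist}, this proves the first claim. Matching the values of $s$, we see that $y$ follows $x$ within $2\rho$ on $[t_1-R/4,t_1+R/4]$.

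The segment from $x$ to $x+\xi$ lies in $\{d\le5\rho\}$, where $V=\lam d^2$. On this segment $|\xi\cdot\dot\gam(s(z))|\le C\rho|\xi|$, so \eqref{dist} gives $D^2V[\xi,\xi]\ge\lam|\xi|^2$. Lemma \ref{lem:contract} applies with $b=16\rho^2$ and $\Lambda=\rho^{-3/2}$, since $\Lambda b=16\rho^{1/2}$ and $\lam^{5/2}=\rho^{1/8}$.
\end{proof}

The next result is our closing criterion. Distances to $\cC$ are measured in $C^{2,\sig}$.

\begin{prop}\label{prop:criterion}
Let $K$ be large. Let $W$ be smooth with $\|W\|_{C^2}\le\eta_0/2$ and $\|W\|_{C^4}\le e^{\sqrt K}$. If some loop of period $T\ge1$ has $a_W\le\exp(-KT^{1/5})$, then $\dist(W,\cC)\le Ce^{-cK}$.
\end{prop}

\begin{proof}
Take the smallest such $T$. Let $\gam$ minimize $a_W$ among the loops of period $T$, and put $m=\exp(-KT^{1/5})\le e^{-K}$. If $g(\gam)$ is small, Lemma \ref{lem:cut} gives a loop with period in $(2,T/2]$ and action at most $m+C_*g(\gam)^2$. By the minimality of $T$,
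\[
m+C_*g(\gam)^2>m^{2^{-1/5}}\ge m^{0.88}.
\]
So $g(\gam)\ge cm^{0.44}$ in all cases, and \eqref{channel-hyp} holds with $\rho=m^{0.45}$. Let $V$ be the channel, so that $\lam=m^{0.0225}$.

Put $\rho_1=m^{0.48}$. On $\{d\ge\rho_1\}$ we have $V\ge\lam\rho_1^2=m^{0.9825}>3m$. By Lemma \ref{lem:confine}(iii), every static curve of $W+V$ satisfies $J(x;t-2,t+2)\le Cm^{0.96}$. This is much smaller than $\lam\rho^2=m^{0.9225}$. Hence all static curves are cheap on $\R$.

Let $x$ be one of them, and let $t_2$ be the time at which $s(x(t))$ has made one turn from $s(x(0))$. Letting $R\to\infty$ in Lemma \ref{lem:channel}, we get $x(0)=x(t_2')$ with $t_2'>0$. By the graph property $x$ is periodic. Thus $W+V\in\cC$, and \eqref{channel-norm} finishes the proof.
\end{proof}

We now show that the criterion can be reached when all loops of small action are long.

\begin{prop}\label{prop:long}
Let $\del$ be small. Let $W$ be smooth with $\|W\|_{C^2}\le\eta_0/4$ and $\|W\|_{C^4}\le\del^{-2}$. Suppose that
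\begin{equation}\label{long}
a_W(\gam)>\del^3\quad\text{for all loops with period in }[1,\del^{-1/5}].
\end{equation}
Then $\dist(W,\cC)\le C\del^{c}$.
\end{prop}

\begin{proof}
Put $m=\del^3$. Let $T\ge1$ be the smallest period of a loop with $a_W\le m$, and let $\gam$ be a minimizer for this period. Then $T>\del^{-1/5}$. The two loops in Lemma \ref{lem:cut} would both have action larger than $m$, so $C_*g(\gam)^2\ge m$. Thus \eqref{channel-hyp} holds with $\rho=\sqrt{m/A}$. Let $V$ be the channel. We have
\[
\lam^{3/2}T\ge c\del^{9/80}T\ge cT^{7/16}.
\]

Let $x$ be the static curve of $W+V$ from Lemma \ref{lem:confine}(i), so that $J(x;0,100T)\le100m$. Divide $[0,100T]$ into $q=\lceil800m/(c_0\lam\rho^2)\rceil$ intervals of equal length $R_0$. Then $c\lam T\le R_0\le T$, and in particular $R_0$ is large. At least half of the intervals have total cost at most $c_0\lam\rho^2/4$. On each of these, $x$ is cheap except within distance $2$ of the endpoints.

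By Lemma \ref{lem:channel}, $s\circ x$ maps the middle third of each such interval onto an arc of $\R/T\Z$ with length in $[R_0/6,2R_0/3]$. The sum of these lengths is at least $qR_0/12>T$, so two of the arcs meet. Apply Lemma \ref{lem:channel} with $y=x$ and $R=R_0/4$, and then use \eqref{close}. We obtain a loop with period $T'\in[1,101T]$ and
\[
a_{W+V}\le C\exp(-c\lam^{3/2}T)\le C\exp(-cT^{7/16})\le\exp(-KT'^{1/5}),\qquad K=\del^{-1/25}.
\]
The last inequality holds because $K\le T^{1/5}$ and $2/5<7/16$. By \eqref{channel-norm}, $\|W+V\|_{C^4}\le C\del^{-3}\le e^{\sqrt K}$ and $\|V\|_{C^{2,\sig}}\le C\del^c$. Proposition \ref{prop:criterion} applies to $W+V$.
\end{proof}

\section{Self-attracting loops}\label{sec:attract}

\begin{defn}
A potential in $\cP$ is \emph{contracting} if there are $\rho_0,\beta,C'>0$ such that $|\xi(t)|\le C'e^{-\beta\dist(t,\partial I)}$ whenever one of its static curves follows another within $\rho_0$ on an interval $I$.
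\end{defn}

\begin{prop}\label{prop:attract}
For every small $\del$ there is a smooth $W$ with $\|W\|_{C^{2,\sig}}\le C\del^{1/20-\sig}$ and $\|W\|_{C^4}\le\del^{-2}$, for which one of the following holds.
\begin{itemize}
\item[(a)] $W$ satisfies \eqref{long}.
\item[(b)] There is a smooth $V$ with $\|V\|_{C^{2,\sig}}\le C\del^{1/4}$ such that all potentials in a $C^2$ neighborhood of $W+V$ are contracting.
\end{itemize}
\end{prop}

\begin{proof}
\emph{Step 1. The loop.} Put $\eta=\del^{21/20}$ and $k(z)=\log(|z|^2+\del^2)$. For a loop $\gam$ of period $T$, define
\[
W_\gam(z)=\frac\eta T\int_0^Tk(z-\gam(s))\,ds,\qquad
\cE(\gam)=\frac1T\int_0^T\Big(L(\gam,\dot\gam)+\frac12W_\gam(\gam)\Big)\,ds .
\]
The interaction term is bounded, and continuous under uniform convergence. By Tonelli's compactness and semicontinuity theorem, $\cE$ has a minimizer $\gam$ among the loops with period in $[1,\del^{-1/5}]$. Let $T$ be its period, and put $W=W_\gam$.

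Gaussian kernels are positive definite, and
\[
k(z)=2\log\del+\int_0^\infty\big(1-e^{-r|z|^2/\del^2}\big)e^{-r}\,\frac{dr}r .
\]
Hence $\iint k(z-z')\,d\nu(z)\,d\nu(z')\le0$ for every signed measure $\nu$ of total mass zero. Apply this to the difference of the normalized time measures of $\gam$ and of a competitor $\gam'$ with period $T'\in[1,\del^{-1/5}]$. Expanding the quadratic term gives
\begin{equation}\label{selfmin}
0\le\cE(\gam')-\cE(\gam)\le\frac{a_W(\gam')}{T'}-\frac{a_W(\gam)}{T}.
\end{equation}
In particular, $\gam$ is a closed $W$-orbit. We have $\|W\|_\infty\le C\eta|\log\del|$ and $\|DW\|_\infty\le\eta/\del\le1$. Since there are loops with arbitrarily small $a_0$, \eqref{selfmin} shows that $a_W(\gam)/T\to0$ as $\del\to0$. So $\gam$ is regular, $|\ddot\gam|\le C$, and (P) applies.

\emph{Step 2. The potential.} Fix $z\in\cN$. There are at most $CT$ passages $s_i$ of $\gam$ in a period, and $|z-\gam(s)|\ge r_0$ outside the intervals $|s-s_i|\le\tau_0$. Since $|D^jk(z)|\le C(|z|+\del)^{-j}$ for $1\le j\le4$, (P) gives
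\[
|DW|\le C\eta|\log\del|,\qquad|D^jW|\le C\eta\del^{1-j}\quad(j=2,3,4).
\]
These imply the stated bounds on $W$. We claim that
\begin{equation}\label{convex}
D^2W(z)[\xi,\xi]\ge c\del^{1/4}|\xi|^2\quad\text{if }|z-\gam(s)|\le3\del\text{ and }|\xi\cdot\dot\gam(s)|\le\tfrac12|\xi||\dot\gam(s)|
\end{equation}
for some $s$. Let $l_i(s)=\gam(s_i)+(s-s_i)\dot\gam(s_i)$. By (P), replacing $\gam$ by $l_i$ on $|s-s_i|\le\tau_0$ changes $\int D^2k(z-\gam(s))\,ds$ by at most
\[
C\int_0^{\tau_0}\frac{r^2}{(r+\del)^3}\,dr\le C|\log\del| .
\]
Extending the integral to the whole line changes it by at most $C$. The identity $\frac{d}{dr}\int_\R\log(s^2+r^2)\,ds=2\pi$ for $r>0$, with the derivative taken under the integral sign, gives
\[
\int_\R D^2k(z-l_i(s))\,ds=\frac{2\pi}{|\dot\gam(s_i)|}D^2\sqrt{\dist(z,l_i)^2+\del^2}.
\]
On a vector $\xi$, this quadratic form is at least $c\del^2(d_i+\del)^{-3}|\xi_i^\perp|^2$, where $\xi_i^\perp$ is the part of $\xi$ orthogonal to $l_i$. Thus every line contributes a nonnegative amount. Under the hypotheses of \eqref{convex}, one passage has $d_i\le3\del$ and $|\xi_i^\perp|^2\ge|\xi|^2/2$. Therefore
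\[
D^2W(z)[\xi,\xi]\ge\frac\eta T\Big(\frac c\del-CT|\log\del|\Big)|\xi|^2 ,
\]
and \eqref{convex} follows from $T\le\del^{-1/5}$.

\emph{Step 3. Confinement.} Suppose that (a) fails. Then \eqref{selfmin} gives $a_W(\gam)\le\del^3T\le\del^{2.8}$. Put $d=\dist(\cdot,\gam)$. For $\rho>0$, mollifying an indicator function gives a smooth $\chi_\rho$ with values in $[0,1]$ such that $\chi_\rho=0$ on $\gam$, $\chi_\rho=1$ on $\{d\ge\rho/2\}$, and $|D^j\chi_\rho|\le C\rho^{-j}$ for $j\le3$. Define
\[
V=\del^{2.3}\chi_\del+\rho_1^{2.3}\chi_{\rho_1},\qquad\rho_1=\del^{1.2}.
\]
Then $\|DV\|_\infty\le C\del^{1.3}$, $\|D^2V\|_\infty\le C\del^{0.3}$, and $\|V\|_{C^{2,\sig}}\le C\del^{1/4}$.

Let $U\ge0$ with $\|U\|_{C^2}\le\del^3$. Up to additive constants, the potentials $W'=W+V+U$ fill a $C^2$ neighborhood of $W+V$. Apply Lemma \ref{lem:confine} to $W$ and $V+U$, with $m=2\del^{2.8}$. Since $\rho_1^{2.3}=\del^{2.76}>3m$, part (iii) gives $J(x;t-2,t+2)\le C\del^{2.4}$ for all static curves $x$ of $W'$. Part (ii), with $\rho=\del$ and $\kappa=\del^{2.3}$, then shows that for every $t$ there is $s$ with
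\begin{equation}\label{near}
|x(t)-\gam(s)|<\del,\qquad|\dot x(t)-\dot\gam(s)|\le C\del .
\end{equation}

\emph{Step 4. Contraction.} We have $\|DW\|_\infty,\|DW'\|_\infty\le\del$. By \eqref{near} and Gronwall's inequality, $x(t+\cdot)$ and $\gam(s+\cdot)$ are $C\del$-close in $C^1([0,1])$. So the excess of $x$ for the \emph{zero} potential satisfies
\[
e_0(x;t,t+1)\le a_0(\gam)+C\del\le a_W(\gam)+2T\|W\|_\infty+C\del\le\del^{3/4}.
\]
Suppose that a static curve of $W'$ follows $x$ within $\del$. By \eqref{convex}, \eqref{near} and the bounds on $D^2V$ and $D^2U$, we have $D^2W'[\xi,\xi]\ge\lam|\xi|^2$ on the segment from $x$ to $x+\xi$, with $\lam=c\del^{1/4}$. Apply Lemma \ref{lem:contract} with $(0,W')$ in place of $(W,V)$, $\Lambda=1$ and $b=\del^{3/4}$. Its hypotheses hold because $\lam^{5/2}=c\del^{5/8}$. Hence $W'$ is contracting.
\end{proof}

\section{Contracting Aubry sets}\label{sec:contracting}

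\begin{prop}\label{prop:contracting}
Let $W_1$ be smooth with $\|W_1\|_{C^2}\le\eta_0/4$. If all potentials in a $C^2$ neighborhood of $W_1$ are contracting, then $\dist(W_1,\cC)=0$.
\end{prop}

\begin{proof}
\emph{Step 1. A quadratic bound for $\al$.} Fix an integer $j>n/2+4$, so that the Sobolev space $\cH=H^j(M)$ embeds compactly in $C^4$. For large $\Gamma$, the function
\[
U\mapsto\al(W_1+U)-\Gamma\|U\|_\cH^2
\]
attains its maximum at some $U_0$ with $\|U_0\|_\cH\le C/\Gamma$. Thus $W=W_1+U_0$ is contracting, and is as close to $W_1$ in $C^4$ as we wish. Let $\mu$ be a Mather measure of $W$. By the graph property, we may view it as an invariant measure of the Lipschitz flow $\Phi_t$ of static curves on $\cA=\cA(W)$. By \eqref{mather} and maximality, for $\varphi\in\cH$,
\[
-\int\varphi\,d\mu\le\al(W+\varphi)-\al(W)\le2\Gamma\langle U_0,\varphi\rangle_\cH+\Gamma\|\varphi\|_\cH^2 .
\]
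Scaling $\varphi$ shows that the two linear terms agree. So $\vartheta_\varphi=\al(W)-\al(W+\varphi)$ satisfies
\begin{equation}\label{quad}
0\le\int\varphi\,d\mu-\vartheta_\varphi\le\Gamma\|\varphi\|_\cH^2 .
\end{equation}
Along a static curve $x$ of $W$, with $f_\varphi=u_{W+\varphi}-u_W$,
\begin{equation}\label{cobound}
e_{W+\varphi}(x;t_1,t_2)=\int_{t_1}^{t_2}\varphi(x)\,dt-(t_2-t_1)\vartheta_\varphi-f_\varphi(x(t_2))+f_\varphi(x(t_1)).
\end{equation}
By \eqref{quad}, the $\mu$-average of this nonnegative quantity is at most $\Gamma(t_2-t_1)\|\varphi\|_\cH^2$.

We claim that there are arbitrarily large $\ell$ for which
\begin{equation}\label{fast}
\text{some loop with period in }[1,\ell^{9/2}]\text{ has }a_W\le e^{-\ell}.
\end{equation}
Suppose that \eqref{fast} fails for all large $\ell$. In Steps 2--4, constants may depend on $W$ and $\Gamma$.

\emph{Step 2. Most static arcs are determined by their endpoints.} For large $\ell$, put
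\[
\rho=e^{-2\ell},\qquad R=\ell^{22/5},\qquad p=n+2j+6,\qquad r=\rho^p .
\]
Choose at most $C\rho^{-n}$ balls $B(z_i,\rho)$ which cover $M$. Choose functions $\psi_i\ge0$ which equal $1$ on $B(z_i,2\rho)$, vanish outside $B(z_i,3\rho)$, and satisfy $\|\psi_i\|_\cH\le C\rho^{-j}$. Put $\varphi_i=\rho^{p-2}\psi_i$. Let $Z$ be the set of $z\in\cA$ whose static curve $x(t)=\Phi_tz$ satisfies
\[
\sum_ie_{W+\varphi_i}(x;-R-1,R+1)>r .
\]
By Step 1 and Markov's inequality,
\[
\mu(Z)\le CR\rho^{-n}\rho^{2p-4-2j}\rho^{-p}=CR\rho^2\le\rho .
\]

Let $x,y$ be static curves with $x(0),y(0)\notin Z$. Suppose that
\begin{equation}\label{ends}
|x(t_-)-y(t_-')|\le2r,\quad|x(t_+)-y(t_+')|\le2r,\quad\text{where }|t_\pm\mp R|,\,|t_\pm'\mp R|\le1 .
\end{equation}
We show that
\begin{equation}\label{middle}
|y(h)-x(0)|\le Ce^{-\beta R}\qquad\text{for some }|h|\le3 .
\end{equation}
Since the flow is Lipschitz, this assertion is symmetric in $x$ and $y$, up to the constant. So we may assume that $t_+'-t_-'\ge t_+-t_-$.

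We have $\vartheta_{\varphi_i}\ge0$, and the functions $f_{\varphi_i}$ are uniformly Lipschitz. Subtracting \eqref{cobound} for the two arcs and dividing by $\rho^{p-2}$, we get
\[
\int_{t_-'}^{t_+'}\psi_i(y)\,dt\ge\int_{t_-}^{t_+}\psi_i(x)\,dt-C\rho^2 .
\]
If the arc of $x$ meets $B(z_i,\rho)$, the integral on the right is at least $c\rho$. Then the arc of $y$ meets $B(z_i,3\rho)$. Thus every point of $x([t_-,t_+])$ is within $4\rho$ of $y([t_-',t_+'])$.

By \eqref{close}, \eqref{short2} and the failure of \eqref{fast},
\[
|y(t)-y(t')|>10\rho\qquad\text{if }\tau_0\le|t-t'|\le2R+4 .
\]
By (P), each $x(t)$ with $t\in[t_-,t_+]$ therefore has exactly one passage of $y$ in $[t_-'-1,t_+'+1]$ at distance at most $4\rho$, and this passage depends continuously on $t$. So $y$ follows $x$ within $4\rho$ on $[t_-,t_+]$, and $\phi(t_-)=t_-'+O(\rho)$. By \eqref{lip}, $|\phi(0)|\le2+CR\rho\le3$. Since $W$ is contracting, \eqref{middle} follows.

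\emph{Step 3. Counting.} Say that a Borel set $E\subset\cA$ is \emph{$(Q,\ell)$-covered} if there is a set $F\subset\cA$ of at most $Q$ points such that every $z\in E$ satisfies $\dist(\Phi_hz,F)\le e^{-2p\ell}$ for some $|h|\le1$. If this holds, we claim that
\[
E'=(\Phi_RE\cap\Phi_{-R}E)\setminus Z\quad\text{is $(3Q^2,\ell^4)$-covered.}
\]
Indeed, sort the points $z\in E'$ into at most $Q^2$ classes, according to the points of $F$ which serve for $\Phi_{-R}z$ and for $\Phi_Rz$. Two static curves starting in one class satisfy \eqref{ends}. Choose a point $z$ in each class. By \eqref{middle}, the three points $\Phi_{-2}z,z,\Phi_2z$ serve for the whole class, with error $Ce^{-\beta R}\le e^{-2p\ell^4}$. This proves the claim. Moreover,
\[
\mu(\cA\setminus E')\le2\mu(\cA\setminus E)+e^{-2\ell}.
\]

\emph{Step 4. A fast return.} For large $\ell_0$, the set $E_0=\cA$ is $(Q_0,\ell_0)$-covered with $\log(3Q_0)\le C\ell_0$. Iterating Step 3 gives $(Q_i,\ell_i)$-covered sets $E_i$ with
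\[
\log\ell_i=4^i\log\ell_0,\qquad\log(3Q_i)\le C2^i\ell_0,\qquad\mu(\cA\setminus E_i)\le2^ie^{-2\ell_0}.
\]
Choose $i$ with $\ell_0\le2^i<2\ell_0$. If $\ell_0$ is large, then $Q_i\le\ell_i$ and $\mu(E_i)\ge1/2$.

By invariance of $\mu$, there is $z$ such that $\Phi_{4l}z\in E_i$ for at least $Q_i+1$ of the integers $0\le l\le2Q_i+1$. Two of these visits are served by the same point. So a static curve returns to distance at most $2e^{-2p\ell_i}$ after a time between $2$ and $8Q_i+6$. By \eqref{close}, \eqref{fast} holds for $\ell=\ell_i$. This contradiction proves the claim of Step 1.

\emph{Step 5. Conclusion.} Take a loop as in \eqref{fast}, with $\ell$ large. Take a smooth $W'$ so close to $W$ in $C^4$ that $a_{W'}\le2e^{-\ell}$ on this loop. Then $W'$ satisfies the hypotheses of Proposition \ref{prop:criterion} with $K=\ell^{1/10}/2$. Letting $\ell\to\infty$ and $W'\to W$ gives $\dist(W,\cC)=0$. Finally, let $\Gamma\to\infty$.
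\end{proof}

\begin{proof}[Proof of Theorem {\rm\ref{thm:main}}]
By Theorem \ref{thm:CI}, it suffices to show that $\dist(0,\cC)=0$, and we may assume that $0\notin\cC$. Let $W$ be given by Proposition \ref{prop:attract}. In case (a), Proposition \ref{prop:long} gives $\dist(W,\cC)\le C\del^c$. In case (b), Proposition \ref{prop:contracting} gives $\dist(W+V,\cC)=0$. In both cases $\dist(0,\cC)\le C\del^c$. Let $\del\to0$.
\end{proof}

\begin{proof}[Proof of Corollary {\rm\ref{cor:main}}]
Openness is part of Theorem \ref{thm:CI}. For density, apply Theorem \ref{thm:main} to $H-V_0$ for each $V_0\in C^\infty(M)$.
\end{proof}

\section{Application}\label{sec:app}

\begin{proof}[Proof of Theorem {\rm\ref{thm:app}}]
By Corollary \ref{cor:main}, it is enough to consider $V\in\cO$. The graph property shows that $\cM$ is a point or a simple closed curve, traced by one static curve. This curve has zero excess with respect to every solution of (E). So the difference of two solutions is constant on $\cM$. Since $\cM$ is a uniqueness set \cite{Fa,MT}, the difference is constant on $\T^n$. For $y\in\cM$, the function $S_V(\cdot,y)$ is a solution which vanishes at $y$ \cite{Fa,FS}. This proves (i).

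By \cite[Theorem 3.1]{DS} (see also \cite[Theorem 1.3]{MT}), $u(\cdot,t)+\al(V)t$ converges uniformly to a solution of (E) whose value at $y\in\cM$ is $\min_z\{u_0(z)+S_V(y,z)\}$. Together with (i), this gives (ii).
\end{proof}

\end{document}
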